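\documentclass[11pt]{article}
\usepackage{times,fullpage,amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\calA}{\mathcal A}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calG}{\mathcal G}
\newcommand{\calO}{\mathcal O}
\newcommand{\Rej}{\mathrm{Rej}}
\newcommand{\Cay}{\mathrm{Cay}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rank}

\title{Locally Testable Codes and Cayley Graphs\\ with Logarithmic Redundancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gopalan, Vadhan and Zhou (2013) characterized locally testable codes by means of Cayley graphs over $\F_2^h$, and asked whether such codes can have constant distance and only $O(\log n)$ parity checks. We show that they can.
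\begin{enumerate}
\item For every $d$ there are binary linear codes of length $n$, distance at least $d$ and dimension $n-O_d(\log n)$, with a tester that makes $n/d$ queries and has soundness $\Omega(1/d)$ up to distance $d$. The best previous constructions, based on Reed--Muller codes, have redundancy $(\log n)^{\Theta(\log d)}$.
\item Consequently, there are Cayley graphs over $\F_2^h$ with $2^{\Omega_d(h)}$ generators, $d$-wise independent, whose metric truncated at $d$ embeds into $\ell_1$ with distortion independent of $d$. There are also $N$-vertex small-set expanders with $N^{\Omega_\eps(1)}$ eigenvalues above $1-\eps$, improving on the $\exp((\log N)^{\Omega_\eps(1)})$ of Barak et al.\ (2012).
\end{enumerate}
\end{abstract}

\section{Introduction}

The theorems of Gopalan, Vadhan and Zhou~\cite{GVZ} say that three kinds of objects exist or fail to exist together: locally testable codes, Cayley graphs that embed well into $\ell_1$, and derandomized hypercubes. They leave existence open in two parameter regimes, one of which has since been settled. In this work we settle the other, with the optimal dependence on the blocklength.

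We begin with the coding problem, and then turn to the two kinds of graphs.

\subsection{Locally Testable Codes}

A \emph{tester} for a linear code $\calC\subseteq\F_2^n$ is a distribution $\calD$ on $\calC^\perp$. It rejects a word $x$ with probability $\Rej(x)=\Pr_{\alpha\gets\calD}[\alpha\cdot x=1]$. Its query complexity is the largest weight in its support, and it is \emph{$\eps$-smooth} if it reads each coordinate with probability at most $\eps$. We write $\dist(x,\calC)$ for the unnormalized Hamming distance, and call $n-\dim\calC$ the \emph{redundancy}. The two regimes of~\cite{GVZ} now stand as follows.

\begin{description}
\item[Linear distance.] Codes with constant rate, relative distance and query complexity were constructed by Dinur et al.~\cite{DELLM} and by Panteleev and Kalachev~\cite{PK}.
\item[Constant distance.] Here $d$ is fixed and $n$ grows. One wants $O(n/d)$ queries and soundness $\Omega(1/d)$, with the rejection probability capped at a constant. Reed--Muller codes achieve this with redundancy $(\log n)^{\Theta(\log d)}$~\cite{BKSSZ}. Lifted codes~\cite{GKS,HRS} improve on them slightly, but keep an exponent of order $\log d$, and we know of no better construction. The question posed in~\cite[Section 1.1]{GVZ} is whether redundancy $c_d\log n$ can be achieved.
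\end{description}

Our main theorem answers this question.

\begin{Thm}\label{thm:main}
There is an absolute constant $c>0$ with the following property. For every $d\ge3$ there are a constant $c_d$ and, for infinitely many $n$, a linear code $\calC\subseteq\F_2^n$ such that:
\begin{enumerate}
\item $\calC$ has dimension at least $n-c_d\log n$ and distance at least $d$.
\item $\calC$ has a $(1/d)$-smooth tester that makes at most $n/d$ queries and satisfies
\[\Rej(x)\ \ge\ c\cdot\min\{\dist(x,\calC)/d,\ 1\}\qquad\text{for all }x\in\F_2^n.\]
\end{enumerate}
\end{Thm}

By the Hamming bound, redundancy $\Omega(\log n)$ is necessary even without a tester. It is essential that $c$ does not depend on $d$: a BCH code, tested by applying a uniformly random parity check with probability $1/d$, has the same smoothness but only $c=\Theta(1/d)$.

\subsection{Metric Embeddings of Cayley Graphs}

Call $S\subseteq\F_2^h$ \emph{$d$-wise independent} if it has no linear dependency of length less than $d$. Let $d_\calG$ be the shortest-path metric of $\calG=\Cay(\F_2^h,S)$. Under the correspondence of~\cite[Theorem 1]{GVZ}, capping the rejection probability amounts to truncating this metric.

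\begin{Cor}\label{cor:metric}
For every $d\ge 3$ and infinitely many $h$ there is a $d$-wise independent generating set $S\subseteq\F_2^h$ with $|S|\ge2^{h/c_d}$ such that $\min\{d_\calG,d\}$ embeds into $\ell_1$ with distortion at most $1/c$.
\end{Cor}

Reed--Muller codes give only $|S|=\exp(h^{\Theta(1/\log d)})$.

\subsection{Spectral Properties of Cayley Graphs}

Arora, Barak and Steurer~\cite{ABS} proved that an $N$-vertex small-set expander has at most $N^{O(\eps)}$ eigenvalues above $1-\eps$, and asked how many it can actually have. The short code of Barak et al.~\cite{BGH} gives $\exp((\log N)^{\beta})$ of them, for a small $\beta=\beta(\eps)>0$. We show that the answer is polynomial in $N$.

\begin{Cor}\label{cor:sse}
For every $\eps>0$ there are $\beta,\tau>0$ and, for infinitely many $N=2^h$, a weighted Cayley graph on $\F_2^h$ such that:
\begin{enumerate}
\item At least $N^\beta$ eigenvalues of the random walk are at least $1-\eps$.
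\item Every set of at most $\tau N$ vertices has edge expansion at least $1-\eps$.
\end{enumerate}
\end{Cor}

\subsection{Perspective}

The parity checks of a high-rate Reed--Muller code are all the polynomials of some degree $r$ in $\log n$ variables. We keep only a few of them. We identify the $n$ coordinates with the codewords of a \emph{base code} $\calA$ of length $O_d(\log n)$, and keep the polynomials that look at a bounded \emph{window} of the codeword. There are $O_d(\log n)$ windows, which gives the redundancy.

A word that is rarely rejected looks, in most windows, like a short list of local codewords. We must assemble these into a short list of codewords of $\calA$, and there are three obstacles. The lists might glue into a nontrivial covering space instead of separate sheets. The sheets might be far from $\calA$. Finally, some discrepancy might survive in a few windows. We overcome them with a base code on $\SL_3$ that is constrained on both the left and the right, and whose $r$-fold products have large distance even after Frobenius twists. The local codes then have very low rate, so counting constraints does not show that $\calA$ has positive rate. We prove this by a direct construction of codewords.

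Two questions remain. Our $c_d$ is $\exp(\exp(O(d\log d)))$, while the lower bound is $\Omega(d)$. Accordingly, the exponent $\beta$ in Corollary~\ref{cor:sse} is far below $\eps$. Also, we do not know whether the truncation in Corollary~\ref{cor:metric} can be removed with distortion independent of $d$, so we do not obtain the uncapped form of~\cite[Corollary 3]{GVZ}.

\section{Reed--Muller Codes revisited}

Let $V$ be an $\F_2$-space of dimension greater than $r$, and let $x\in\F_2^V$. A set $Z\subseteq V$ \emph{represents} $x$ if
\[\sum_{v\in V}x_v\,p(v)=\sum_{z\in Z}p(z)\qquad\text{for every $p:V\to\F_2$ of degree at most $r$.}\]
Let $\rk(x)$ be the least size of such a set. This is the distance from $x$ to the Reed--Muller code of degree $\dim V-r-1$. That code has minimum distance $2^{r+1}$, which gives the first part of the next lemma. The second part is~\cite[Theorem 1]{BKSSZ} in our normalization.

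\begin{Lem}\label{lem:rm}
\begin{enumerate}
\item At most one set of size less than $2^r$ represents $x$.
\item There is an absolute constant $c_0\in(0,1]$ such that, for a uniformly random affine subspace $W\subseteq V$ of codimension $r$,
\[\Pr\Big[\sum_{v\in W}x_v=1\Big]\ \ge\ c_0\,2^{-r}\min\{\rk(x),2^r\}.\]
\end{enumerate}
\end{Lem}

\section{A Base Code on $\SL_3$}

From now on, $O(\cdot)$ hides absolute constants only. Given $d$, we choose parameters in the following order.
\begin{itemize}
\item $\ell$ is the least prime exceeding both $(2d)!$ and a sufficiently large absolute constant.
\item $\eta=\ell^{-7}$, $L=d/\eta$, $\theta=\eta/L^2$, and $r$ is least with $2^r>L$.
\item $\nu=2^{O(r)}$, and $\sigma$ is a coloring of $\Z_\nu$ with six colors such that
\begin{equation}\label{eq:pattern}
\text{for every color $K$ and all $j_1,\dots,j_r\in\Z_\nu$, some $j$ has $\sigma(j-j_i)=K$ for all $i$.}
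\end{equation}
\item $q=2^w$, where $w$ is the least multiple of $\ell-1$ with $40r\nu q^{-1/r}\le\theta$.
\item $Q=q^\nu$, $\F=\F_Q$ and $D=40\nu Q/q$.
\end{itemize}
A random coloring satisfies \eqref{eq:pattern}. Indeed, at least $\nu/r^2$ of the sets $\{j-j_1,\dots,j-j_r\}$ are pairwise disjoint, so the failure probability is at most $6\nu^r(1-6^{-r})^{\nu/r^2}$, which is less than $1$ for a suitable $\nu=2^{O(r)}$.

\subsection{The group}

Let $m>1$ be coprime to $w\nu$. This is the only parameter that grows. Let $t$ generate $\F_{2^m}$ over $\F_2$, so that $R=\F[t]$ is the field with $Q^m$ elements. Put $G=\SL_3(R)$, and let $\mu$ be the uniform measure on $G$. Following Kaufman and Oppenheim~\cite{KO}, we use the subgroups
\[H_1=1+\F E_{12},\qquad H_2=1+\F E_{23},\qquad H_3=1+\F\,tE_{31},\qquad K_a=\langle H_i:i\ne a\rangle .\]
Each $K_a$ is a Heisenberg group of order $Q^3$. Fix $\zeta\in\F$ of order $\ell$, and let $T$ be generated by $\mathrm{diag}(\zeta,1,\zeta^{-1})$. This matrix acts on each $H_i$ by a scalar other than $1$. Hence $T$ normalizes $H_i$ and $K_a$, and $TK_a$ is generated by elements of order $\ell$.

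The group $G\times G$ acts on the $3\times3$ matrices over $R$ by $(g_1,g_2)\,g=g_1gg_2^{-1}$. We regard $H_i,K_a,T$ as subgroups of the left factor, and write $H_i',K_a',T'$ for their copies in the right factor $G'$. The six groups $K_a,K_b'$ are called \emph{directions}, and we use them as the colors of $\sigma$. Each direction acts freely on $G$.

The basis $t^iE_{ab}$ identifies the matrices with $\F^M$, where $M=9m$. As a group of operators on $\F^M$, each direction has the form
\[K=\{1+y_1N_1+y_2N_2+y_3N_3\ :\ y\in\F^3\}.\]
Here the $N_i$ have entries in $\F_2$, $N_1N_2=N_3$, and all other products $N_iN_{i'}$ vanish. We call $y$ the \emph{coordinates} on $K$. The first two coordinate axes are the two groups $H_i$ (or $H_i'$) that generate $K$.

Let $\lambda=Q^{-1/2}$; our choices give $\sqrt{2\lambda}\le\theta$. In an orthogonal representation, let $\Delta_i$ be the identity minus the average over $H_i$. The next lemma is standard, and is proved in Appendix~\ref{app:expand}. It holds equally for the primed groups.

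\begin{Lem}\label{lem:expand}
\begin{enumerate}
\item If $\{i,j,a\}=\{1,2,3\}$, then $\langle\Delta_iv,\Delta_jv\rangle\ge-\lambda\|\Delta_iv\|\|\Delta_jv\|$ in every orthogonal representation of $K_a$.
\item Every real function $v$ on $G$ has variance at most $2\sum_i\|\Delta_iv\|^2$. If $u$ is a function from $G$ to any set, and $\Pr_g[u(\gamma g)\ne u(g)]\le\beta$ for all $\gamma\in\bigcup_iH_i$, then $u$ is constant outside a set of measure $6\beta$.
\item If $X$ is a union of $K_a$-orbits and $Y$ is a union of $K_b$-orbits, with $a\ne b$, then $\mu(X\cap Y)\le\mu(X)\mu(Y)+\theta\sqrt{\mu(X)\mu(Y)}$.
\end{enumerate}
\end{Lem}

\subsection{The code}

For a direction $K$, the \emph{local code} $C_K$ consists of the functions $K\to\F$ that, for every $j$ with $\sigma(j)=K$, are given by a polynomial of total degree at most $D$ in $y_1^{q^j},y_2^{q^j},y_3^{q^j}$. It is $\F$-linear and invariant under affine changes of coordinates. In particular, it is invariant under translations of $K$, and under conjugation by elements that normalize $K$. Define
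\[\calA_K=\{f:G\to\F\ :\ (\kappa\mapsto f(\kappa g))\in C_K\text{ for all }g\in G\},\qquad \calA=\bigcap_K\calA_K .\]

Call a function on a finite set \emph{spread} if it is either identically zero or nonzero on at least a $1-\theta$ fraction of the set.

\begin{Lem}\label{lem:product}
\begin{enumerate}
\item Let $r'\le r$ and $e_1,\dots,e_{r'}\ge0$. Every sum of functions of the form $\prod_{i\le r'}f_i^{2^{e_i}}$, with $f_i\in C_K$, is spread.
\item If a nonzero function on $G$ is spread on every orbit of two different directions on the same side, then its support has measure at least $1-3\theta$. In particular, $\calA$ has relative distance at least $1-3\theta$.
\end{enumerate}
\end{Lem}
\begin{proof}
The residues $e_i\bmod w$ leave a cyclic gap of length at least $w/r$. So we can write $e_i\equiv b+b_i+wj_i\pmod{w\nu}$, with a common $b$ and with $0\le b_i\le w(1-1/r)$. Choose $j$ as in \eqref{eq:pattern}. Then $f_i$ has degree at most $D$ in the $q^{j-j_i}$-th powers of the coordinates, so $f_i^{2^{e_i}}$ has degree at most $2^{b_i}D$ in their $2^{b+wj}$-th powers. In these variables the whole sum has degree at most $rq^{1-1/r}D\le\theta Q$, and the Schwartz--Zippel lemma applies.

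For the second part, let $s$ be the measure of the support. For each of the two directions, the orbits that meet the support have measure at most $s/(1-\theta)$. Lemma~\ref{lem:expand}(3) gives $s\le s^2/(1-\theta)^2+\theta s/(1-\theta)$, and hence $s\ge(1-\theta)(1-2\theta)$.
\end{proof}

We also need to correct functions that nearly satisfy the constraints. The proof adapts an argument of~\cite{DELLM}, and is deferred to Appendix~\ref{app:correct}.

\begin{Lem}\label{lem:correct}
Let $\beta$ be smaller than a suitable absolute constant. A function $G\to\F$ that is within relative distance $\beta$ of each $\calA_K$ is within relative distance $O(\beta)$ of $\calA$.
\end{Lem}

\subsection{The rate}

\begin{Lem}\label{lem:rate}
$\dim_\F\calA\ge|G|/(2Q^{3\nu})$.
\end{Lem}

To prove this, we set up a way of producing codewords. Let $N_{j,1},N_{j,2},N_{j,3}$ be the matrices of the direction $\sigma(j)$. For a commutative $\F$-algebra $B$, let $K^{(j)}(B)$ be the group of matrices $1+\sum_iy_iN_{j,i}$ with $y\in B^3$. Let $F$ raise every entry of a vector or matrix over $B$ to the power $q$. It respects sums and products, and it fixes each $N_{j,i}$.

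A \emph{chain} over $B$ is a tuple $(v_j,z_j)_{j\in\Z_\nu}$ with $v_j\in B^M$, $z_j\in K^{(j)}(B)$ and
\[v_j=z_jF(v_{j-1})\qquad\text{for all }j\in\Z_\nu.\]
Every $g\in G$ gives a chain $(F^j(g),1)_j$ over $\F$. Chains have the following uniqueness property: \emph{two chains with the same $z_j$ that are congruent modulo a nilpotent ideal $I$ are equal.} Indeed, if their difference has entries in $I$, then by the defining equation it has entries in $I^q$, and so on.

Fix a power $P\ge MQ$ of $Q$. Introduce $3\nu$ variables $\xi_{j,i}$, and put
\[\calO=\F[\xi]/(\xi_{j,i}^P:\text{all }j,i),\qquad e_j=1+\sum_i\xi_{j,i}N_{j,i}.\]
Given a chain $(v,z)$ over $B$, consider the equations
\begin{equation}\label{eq:u}
u_j=e_j\,z_jF(u_{j-1})z_j^{-1}\qquad(j\in\Z_\nu)
\end{equation}
for matrices $u_j$ over $B\otimes\calO$. Iterating them from $u_j=1$ reaches a solution after finitely many steps, because $F$ pushes successive differences into ever higher powers of the nilpotent ideal $(\xi)$. Then $(\tilde v_j,\tilde z_j)=(u_jv_j,\,e_jz_j)$ is a chain over $B\otimes\calO$ that is congruent to $(v,z)$ modulo $(\xi)$. We call it the \emph{perturbation} of $(v,z)$.

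Let $\phi$ be a polynomial over $\F$ in $\nu M$ variables, of degree at most $4\nu P$. Let $\Psi(v,z)\in B$ be the coefficient of the top monomial $\prod_{j,i}\xi_{j,i}^{P-1}$ in $\phi(\tilde v)$. Its formation commutes with homomorphisms of $\F$-algebras. Define $f_\phi(g)\in\F$ to be the value of $\Psi$ on the chain of $g$.

\begin{Lem}\label{lem:codeword}
$f_\phi\in\calA$.
\end{Lem}
\begin{proof}
Fix $j$ and $g$. Over $B=\F[y_1,y_2,y_3]$, put $\kappa(y)=1+\sum_iy_iN_{j,i}$ and consider the chain
\[v_{j+i}=F^i\big(\kappa(y)F^j(g)\big)\quad(0\le i<\nu),\qquad z_j=\kappa(y)\,F^\nu(\kappa(y))^{-1},\qquad z_i=1\quad(i\neq j).\]
Write $\Psi(y)\in B$ for its value. Let $\kappa$ be an element of the direction $\sigma(j)$, and substitute for $y$ the $q^j$-th powers of its coordinates. The result is the chain of $\kappa g$. Since $y^P=y$ on $\F$, it suffices to show that $\Psi(y)$ has degree at most $DP$ and is a polynomial in $y_1^P,y_2^P,y_3^P$.

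\smallskip\noindent\emph{The degree.} The entries of each $v_i$ have degree at most $Q/q$, and those of $z_j^{\pm1}$ have degree at most $3Q$. Put $\beta=6Q/(q-1)$. Give weight $1$ to each $y_i$ and weight $-\beta$ to each $\xi$-variable. The weight of a vector or matrix is the largest weight of a monomial occurring in it.

If $u_{i-1}-1$ has weight at most $-\beta$, then $z_iF(u_{i-1}-1)z_i^{-1}$ has weight at most $6Q-q\beta=-\beta$. Since $e_i-1$ has weight $-\beta$, induction along the iteration \eqref{eq:u} shows that every $u_i-1$ has weight at most $-\beta$. So $\tilde v$ has weight at most $Q/q$, and
\[\deg\Psi(y)\ \le\ 4\nu P\cdot Q/q+3\nu P\beta\ \le\ 40\nu PQ/q\ =\ DP.\]

\smallskip\noindent\emph{The exponents.} Work over $B[\omega_1,\omega_2,\omega_3]/(\omega_1^P,\omega_2^P,\omega_3^P)$, and compare the chains with parameters $y$ and $y+\omega$. We have $z_j(y+\omega)=b\,z_j(y)$, where the coordinates $b_1,b_2,b_3$ of $b$ lie in the ideal $(\omega)$. Thus $b_i^P=0$, and
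\[\xi_{j,1}\mapsto\xi_{j,1}+b_1,\qquad\xi_{j,2}\mapsto\xi_{j,2}+b_2,\qquad\xi_{j,3}\mapsto\xi_{j,3}+b_3+\xi_{j,1}b_2\]
is a well-defined substitution. It sends $e_j$ to $e_jb$. By uniqueness modulo $(\xi,\omega)$, it carries the perturbation of the first chain to the perturbation of the second.

This substitution is a composition of three shifts, each of a single variable by a quantity not involving that variable. Each shift preserves the coefficient of the $(P-1)$-st power of its variable. So the top coefficient is unchanged, that is, $\Psi(y+\omega)=\Psi(y)$.

Now suppose that some monomial of $\Psi$ has $y_i$-exponent $e$ not divisible by $P$. Let $2^s<P$ be the largest power of two dividing $e$. Then $\binom e{2^s}$ is odd, so $\omega_i^{2^s}$ has a nonzero coefficient in $\Psi(y+\omega)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rate}]
We find a large set on which the functions $f_\phi$ take arbitrary values. Choose independent random linear maps $\pi_j:\F^M\to\F^3$, for $j\in\Z_\nu$. Each $g\in G$ is an invertible matrix, so the three vectors $N_{j,i}F^j(g)=F^j(N_{j,i}g)$ are linearly independent. Their images under $\pi_j$ are dependent with probability at most $2/Q\le1/(2\nu)$. We can therefore fix the $\pi_j$ so that, for at least half of the $g$, the images are independent for every $j$. Among these $g$ there is a set $\Omega$ of size at least $|G|/(2Q^{3\nu})$ on which each $\pi_j(F^j(g))$ takes a constant value $\rho_j\in\F^3$.

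Let $g\in\Omega$, and perturb its chain. By \eqref{eq:u} we have $u_j\equiv e_j$ modulo $(\xi)^2$. Hence the $3\nu$ coordinates of the vectors $\pi_j(\tilde v_j)-\rho_j$ lie in $(\xi)$ and have independent linear parts. Their $P$-th powers vanish, so they are the images of the $\xi_{j,i}$ under an automorphism of $\calO$. The annihilator of $(\xi)$ is spanned by the top monomial and is preserved by automorphisms. So the product of the $(P-1)$-st powers of these coordinates is the top monomial times a scalar $s_g\ne0$.

Every function $\phi_0:\F^M\to\F$ is a polynomial of degree at most $MQ\le P$. Take
\[\phi(v)=\phi_0(v_0)\prod_{j,i}\big(\pi_j(v_j)-\rho_j\big)_i^{\,P-1},\]
which has degree at most $4\nu P$. Then $f_\phi(g)=s_g\,\phi_0(g)$ for every $g\in\Omega$. By Lemma~\ref{lem:codeword}, the restriction map $\calA\to\F^\Omega$ is onto.
\end{proof}

\subsection{Relation to previous work}

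\paragraph{Tanner codes with multiplication:} Dinur, Liu and Zhang~\cite{DLZ} introduced polynomial local codes on the complexes of~\cite{KO}, and obtained constant rate when the local rate exceeds $2/3$. Several recent papers obtain positive rate together with a multiplication property~\cite{KoT,GTZ,GJb,Li}. The codes of Gay and Jeronimo~\cite{GJb}, which build on work of Li, Li, Han and Liu, and those of Li~\cite{Li} are also locally testable. We do not use these results, since we need products of arbitrarily many arbitrarily twisted codewords, and constraints on both sides of the group.

\paragraph{Frobenius twists:} Randriambololona~\cite{Ran} controlled the degrees of twisted products in order to construct binary codes with good squares. Gay and Jeronimo~\cite{GJa} use twisted local codes to obtain positive rate for quantum codes. The proof of Lemma~\ref{lem:rate} is modeled on a familiar method of algebraic geometry, in which sections are produced by the trace of Frobenius (see, e.g.,~\cite{Kee}). In that language, chains are the points of a Lang covering, and $\Psi$ is essentially an iterate of the Cartier operator.

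\section{Locally Testable Codes from the Base Code}

\subsection{The construction}

Put $\Lambda_0=TT'$, a group of order $\ell^2$. A \emph{window} is one of the fifteen subgroups $\Lambda=\Lambda_0U$ of $G\times G$, where $U$ is a direction or one of the nine groups $H_iH_j'$. Every window normalizes two directions on the same side. For example, $\Lambda_0K_a$ normalizes every $K_b'$, and $\Lambda_0H_iH_j'$ normalizes both $K_a$ with $a\ne i$.

For a subgroup $\Lambda\le G\times G$ and $g\in G$, the \emph{view} of $f\in\calA$ is the function
\[f_{\Lambda,g}:\Lambda\to\F,\qquad\gamma\mapsto f(\gamma g).\]
The views of all $f\in\calA$ form an $\F_2$-space $V_{\Lambda,g}$. It contains the constant functions, so its dimension exceeds $r$.

Let $n=|\calA|$, and index the coordinates of $\F_2^n$ by $\calA$. Our code is
\[\calC=\Big\{x\in\F_2^{\calA}\ :\ \sum_{f\in\calA}x_f\,p(f_{\Lambda,g})=0\ \text{ for all windows $\Lambda$, all $g\in G$ and all $p$ of degree at most $r$}\Big\},\]
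where $p:V_{\Lambda,g}\to\F_2$ and the degree is taken over $\F_2$.

A word $x$ induces a word on $V_{\Lambda,g}$, by summing over the fibers of $f\mapsto f_{\Lambda,g}$. We write $\rk_{\Lambda,g}(x)$ for the rank of the induced word, and say that a set representing it represents $x$ \emph{at} $(\Lambda,g)$. Thus $x\in\calC$ exactly when all the ranks in windows vanish.

\begin{Lem}\label{lem:window}
Let $\Lambda=\Lambda_0U$ be a window.
\begin{enumerate}
\item If $z\in V_{\Lambda,g}$ is nonzero, then there is $\tau\in\Lambda_0$ such that $z(\tau u)\ne0$ for at least a $1-2\theta$ fraction of $u\in U$.
\item If $\rk_{\Lambda,g}(x)=0$ for at least half of the $g\in G$, then $\rk_{\Lambda,g}(x)=0$ for all $g$.
\end{enumerate}
\end{Lem}
\begin{proof}
If $\gamma$ normalizes a direction $K$ and $f\in\calA$, then $\kappa\mapsto f(\gamma\kappa g)=f(\gamma\kappa\gamma^{-1}\cdot\gamma g)$ lies in $C_K$.

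For the first part, choose $\tau$ so that $u\mapsto z(\tau u)$ is nonzero. If $U$ is a direction, this function lies in $C_U$ and so is spread. If $U=H_iH_j'$, then in each of its two variables it is the restriction of a local codeword to a coordinate axis, and so is spread in each variable. Its support then has density at least $(1-\theta)^2$.

For the second part, the polynomials of degree at most $r$ on $V_{\Lambda,g}$ have the same $\F$-span as the monomials $\prod_{i\le r'}z(\gamma_i)^{2^{e_i}}$ with $r'\le r$ and $\gamma_i\in\Lambda$. So $\rk_{\Lambda,g}(x)=0$ exactly when all the functions
\[g\ \mapsto\ \sum_f x_f\prod_{i\le r'}f(\gamma_ig)^{2^{e_i}}\]
vanish at $g$. By Lemma~\ref{lem:product}(1), each of them is spread on the orbits of every direction that $\Lambda$ normalizes. Now apply Lemma~\ref{lem:product}(2).
\end{proof}

\subsection{Trivializing covers}

Covering spaces are a known obstruction to gluing local lists~\cite{GK,DD}. The next lemma removes this obstruction for our windows.

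A \emph{lift} of $\gamma\in G\times G$ is a permutation of $G\times[k]$ that maps the fiber over each $g$ onto the fiber over $\gamma g$. The \emph{trivial lift} is $(g,i)\mapsto(\gamma g,i)$. Let $\partial(\phi,\psi)$ be the fraction of fibers on which two lifts differ.

\begin{Lem}\label{lem:cover}
Let $1\le k\le2d$. Suppose that each window $\Lambda$ acts on $G\times[k]$ by lifts $\alpha^\Lambda_\gamma$, and that $\partial(\alpha^\Lambda_\gamma,\alpha^{\Lambda'}_\gamma)=O(\eta)$ whenever $\gamma\in\Lambda\cap\Lambda'$. Then the fibers can be renumbered so that every $\alpha_\gamma^\Lambda$ is within $O(\sqrt\eta)$ of the trivial lift.
\end{Lem}

The proof, in Appendix~\ref{app:cover}, uses an idea of Kun and Thom~\cite{KuT}: in the presence of property (T), almost automorphisms can be improved, and so they form a group up to small changes.

\subsection{Decoding}

For a uniformly random window $\Lambda$ and a uniformly random $g\in G$, define
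\[\|x\|=\E_{\Lambda,g}\big[\min\{\rk_{\Lambda,g}(x),2^r\}\big].\]
We can now prove the main result of this section.

\begin{Thm}\label{thm:decode}
If $\|x\|\le d$, then $\dist(x,\calC)\le2\|x\|$.
\end{Thm}
\begin{proof}
\emph{Local lists.} Fix a window $\Lambda=\Lambda_0U$. By Markov's inequality, $\rk_{\Lambda,g}(x)\le L$ for all but a $15\eta$ fraction of $g$. For such $g$, let $Z_\Lambda(g)$ be the representing set of size at most $L$, which is unique by Lemma~\ref{lem:rm}(1).

For $\gamma\in\Lambda$, define $(\gamma z)(\gamma')=z(\gamma'\gamma)$. This gives a linear isomorphism $V_{\Lambda,g}\to V_{\Lambda,\gamma g}$ taking $f_{\Lambda,g}$ to $f_{\Lambda,\gamma g}$. Hence the rank is constant on $\Lambda$-orbits, and $\gamma Z_\Lambda(g)=Z_\Lambda(\gamma g)$. Apply Lemma~\ref{lem:window}(1) to the differences of members of $Z_\Lambda(g)$. It shows that restriction to $\Lambda_0$ is injective on $Z_\Lambda(ug)$ for all but an $L^2\theta=\eta$ fraction of $u\in U$.

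Call $g$ \emph{good} if all fifteen lists $Z_\Lambda(g)$ exist and restrict injectively to $\Lambda_0$. All but an $O(\eta)$ fraction of the points are good. At a good point, each restricted list represents $x$ at $(\Lambda_0,g)$. By uniqueness they are all the same set $Z_0(g)$.

The size of $Z_0(g)$ is the same at any two good points in an orbit of a window. By Lemma~\ref{lem:expand}(2), it equals a constant $k$ outside a set of measure $O(\eta)$. We remove that set from the good points. Since $\|x\|\ge(1-O(\eta))k$, we have $k\le2\|x\|\le2d$. If $k=0$, then $x\in\calC$ by Lemma~\ref{lem:window}(2), so assume $k\ge1$.

\smallskip\noindent\emph{The cover.} Number the elements of $Z_0(g)$ at each good point. This numbers each $Z_\Lambda(g)$ as $z_1^\Lambda(g),\dots,z_k^\Lambda(g)$. At the other points where $|Z_\Lambda(g)|=k$, number this list arbitrarily. The maps $z\mapsto\gamma z$ now define an action of $\Lambda$ on the fibers of $G\times[k]$ over the orbits of rank $k$. Over the remaining orbits, use trivial lifts. Call this action $\alpha^\Lambda$.

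Let $\gamma\in\Lambda\cap\Lambda'$, and suppose that $g$ and $\gamma g$ are good. The lists $Z_\Lambda(g)$ and $Z_{\Lambda'}(g)$ both restrict injectively to representing sets at $(\Lambda\cap\Lambda',g)$, and these sets must coincide. So $z_i^\Lambda(g)$ and $z_i^{\Lambda'}(g)$, which agree on $\Lambda_0$, agree on all of $\Lambda\cap\Lambda'$, and in particular on $\Lambda_0\gamma$. Thus $\alpha_\gamma^\Lambda$ and $\alpha_\gamma^{\Lambda'}$ agree on the fiber over $g$. This verifies the hypothesis of Lemma~\ref{lem:cover}, and we renumber the fibers as it provides.

\smallskip\noindent\emph{The sheets.} At good points put $\tilde f_i(g)=z_i^\Lambda(g)(1)$, which does not depend on $\Lambda$. Elsewhere put $\tilde f_i(g)=0$. Lemma~\ref{lem:cover} gives, for every window $\Lambda$ and every $\gamma\in\Lambda$,
\begin{equation}\label{eq:sheet}
\Pr_g\big[\,g\text{ is good and }z_i^\Lambda(g)(\gamma)=\tilde f_i(\gamma g)\,\big]\ \ge\ 1-O(\sqrt\eta).
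\end{equation}
Take $\Lambda=\Lambda_0K$ for a direction $K$. The restriction of $z_i^\Lambda(g)$ to $K$ lies in $C_K$. Averaging \eqref{eq:sheet} over $\gamma\in K$, and choosing the best $g$ in each $K$-orbit, shows that $\tilde f_i$ is within $O(\sqrt\eta)$ of $\calA_K$. By Lemma~\ref{lem:correct}, it is within $O(\sqrt\eta)$ of some $f_i\in\calA$. So \eqref{eq:sheet} also holds with $f_i$ in place of $\tilde f_i$.

\smallskip\noindent\emph{The remainder.} By Lemma~\ref{lem:window}(1), distinct elements of $V_{\Lambda,g}$ differ on at least a $1/(2\ell^2)$ fraction of $\Lambda$. Average \eqref{eq:sheet} over $\gamma\in\Lambda$ and sum over $i$. With probability at least $1-O(k\ell^2\sqrt\eta)>1/2$, the point $g$ is good and $z_i^\Lambda(g)=(f_i)_{\Lambda,g}$ for every $i$.

Let $x'$ be $x$ plus the unit vectors indexed by $f_1,\dots,f_k$. For each window $\Lambda$, we have just shown that $\rk_{\Lambda,g}(x')=0$ for more than half of the $g$. Lemma~\ref{lem:window}(2) gives $x'\in\calC$, so $\dist(x,\calC)\le k\le2\|x\|$.
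\end{proof}

\subsection{Boosting the tester}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each pair $(\Lambda,g)$ contributes at most $(\ell^2Q^3\log Q+1)^r$ independent parity checks, and Lemma~\ref{lem:rate} gives $|G|\le2Q^{3\nu}\log n$. So the redundancy is at most $c_d\log n$, where
\[c_d=30\,Q^{3\nu}(\ell^2Q^3\log Q+1)^r=\exp(\ell^{O(1)})=\exp(\exp(O(d\log d))).\]
Also $n\to\infty$ as $m\to\infty$.

Suppose that $x\ne0$ has weight less than $d$, and fix $f$ in its support. Since $3\theta d<1$, Lemma~\ref{lem:product}(2) gives a point $g$ at which $f$ differs from every other member of the support. The word induced on $V_{\Lambda,g}$ is then nonzero and has weight less than $2^r$. By Lemma~\ref{lem:rm}(1) its rank is positive, so $x\notin\calC$.

The \emph{basic test} picks a random window $\Lambda$, a random $g$, and a random affine subspace $W\subseteq V_{\Lambda,g}$ of codimension $r$. It sums $x_f$ over all $f$ with $f_{\Lambda,g}\in W$. This is a parity check of $\calC$ of weight exactly $2^{-r}n$, and it contains each coordinate with probability $2^{-r}$. By Lemma~\ref{lem:rm}(2) and Theorem~\ref{thm:decode}, it rejects with probability
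\[p(x)\ \ge\ c_02^{-r}\|x\|\ \ge\ \tfrac12c_02^{-r}\min\{\dist(x,\calC),d\}.\]
We boost it by adding independent tests, as in~\cite[Appendix A]{GVZ}. Draw $J=\lfloor2^r/d\rfloor$ basic tests, keep each with probability $1/2$, and add those that are kept. The resulting tester is $(1/d)$-smooth, makes at most $n/d$ queries, and satisfies
\begin{equation}\label{eq:eig}
1-2\Rej(x)=(1-p(x))^J .
\end{equation}
Since $J\ge2^r/(2d)$, we get $\Rej(x)\ge\frac12(1-e^{-Jp(x)})\ge\frac{c_0}{16}\min\{\dist(x,\calC)/d,1\}$.
\end{proof}

\subsection{Some consequences}

Both corollaries follow by applying the translations of~\cite{GVZ,BGH} to the code $\calC$ and its tester $\calD$. Let $h\le c_d\log n$ be the redundancy of $\calC$.

\begin{proof}[Proof of Corollary~\ref{cor:metric}]
Let $S$ consist of the images of the $n$ unit vectors in $\F_2^n/\calC\cong\F_2^h$. It is $d$-wise independent, and $d_\calG(x,y)=\dist(x+y,\calC)$. The function $\Rej(x+y)$ is an average of cut metrics, hence an $\ell_1$ metric. It is at most $\min\{d_\calG(x,y)/d,1\}$ by smoothness, and at least $c$ times this quantity by Theorem~\ref{thm:main}.
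\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sse}]
Choose $s$ with $(1-c/2)^s\le\eps/2$, and then $d\ge\max\{3,2s/\eps\}$. Take the Cayley graph on $\calC^\perp\cong\F_2^h$ in which a step is the sum of $s$ independent samples from $\calD$. The character indexed by $x\in\F_2^n/\calC$ has eigenvalue $(1-2\Rej(x))^s$, which lies in $[0,1]$ by \eqref{eq:eig}. The unit vectors give $n\ge N^{1/c_d}$ eigenvalues that are at least $1-2s/d\ge1-\eps$. If $\dist(x,\calC)\ge d/4$, the eigenvalue is at most $\eps/2$.

Let $\Pi$ project onto the characters with $\dist(x,\calC)<d/4$. Any $d-1$ coordinates of a uniform element of $\calC^\perp$ are independent and uniform, so Bonami's inequality gives $\|\Pi v\|_4\le3^{d/8}\|v\|_2$. If $v$ is the indicator of a set of density $\rho$, then
\[\|\Pi v\|_2^2\le\|v\|_{4/3}\|\Pi v\|_4\le3^{d/8}\rho^{5/4}.\]
A step from a random vertex of the set therefore stays inside it with probability at most $3^{d/8}\rho^{1/4}+\eps/2$. This is at most $\eps$ when $\rho\le\tau=3^{-d/2}(\eps/2)^4$.
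\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:expand}}\label{app:expand}

This is the angle criterion of~\cite{DJ,EJ}.

(1) The cosets of $H_i$ and $H_j$ in $K_a$ meet like the points and the non-vertical lines of $\F^2$. That incidence graph has normalized second singular value $\lambda$. Hence the product of the two averaging projections has norm at most $\lambda$ on the complement of the $K_a$-invariant vectors. This holds in the regular representation, and therefore in every representation.

Split the space into orthogonal blocks of dimension at most two that are invariant under both projections. On a one-dimensional block, $\langle\Delta_iv,\Delta_jv\rangle\ge0$. On an irreducible two-dimensional block, $\Delta_i$ and $\Delta_j$ project onto lines whose angle has cosine at most $\lambda$. Sum over the blocks and apply Cauchy--Schwarz.

(2) Repeated commutators with $1+E_{23}$ and $1+tE_{32}$ turn $1+yE_{12}$ into $1+yt^sE_{12}$ for every $s$. Further commutators give all elementary matrices, so the $H_i$ generate $G$. Thus the kernel of $\Delta=\sum_i\Delta_i$ on $L^2(G)$ consists of the constants. Part (1) gives $\|\Delta v\|^2\ge(1-2\lambda)\langle\Delta v,v\rangle$, so $\Delta\ge1-2\lambda$ on functions of mean zero. This proves the variance bound. Summing that bound over the indicators of the level sets of $u$ gives $1-\sum_s\mu(u=s)^2\le6\beta$, which proves the second claim.

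(3) If $v$ is $K_a$-invariant with mean zero, then $\Delta v=\Delta_av$, so $\|\Delta_av\|^2\ge(1-2\lambda)\|v\|^2$. The average of $v$ over $H_a$ therefore has norm at most $\sqrt{2\lambda}\,\|v\|\le\theta\|v\|$. So does its average over $K_b\supseteq H_a$. Apply this to $v=1_X-\mu(X)$. \qed

\section{Proof of Lemma~\ref{lem:correct}}\label{app:correct}

We use the bivariate test of Polishchuk and Spielman~\cite[Theorem 9]{PS}. Let $u,v$ be functions on an $N\times N$ grid over a field, where $u$ has degree at most $\theta N$ in the first variable and $v$ has degree at most $\theta N$ in the second. If they differ on less than a $\delta^2$ fraction of the grid, and $2\delta+2\theta<1$, then some polynomial of degree at most $\theta N$ in each variable agrees with both outside a $2\delta^2$ fraction of the grid.

\begin{Lem}\label{lem:ps}
Let $K$ be a left direction and $K'$ a right direction. Let $u\in\calA_K$ and $v\in\calA_{K'}$, and let $X$ be an orbit of $KK'$ with uniform measure $\mu_X$. Some $f:X\to\F$ satisfies the constraints of both $K$ and $K'$, and has
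\[\mu_X(f\ne u)+\mu_X(f\ne v)\le200\,\mu_X(u\ne v).\]
\end{Lem}
\begin{proof}
Let $\rho=\mu_X(u\ne v)$. If $\rho=0$, take $f=u$. If $\rho>1/100$, take $f=0$. Otherwise fix $g\in X$, and pull $u$ and $v$ back to $K\times K'$ by $(\kappa,\kappa')\mapsto\kappa\kappa'g$.

Pick $j$ with $\sigma(j)=K$, and identify $K$ with $\F_{Q^3}$ by using $y_1^{q^j},y_2^{q^j},y_3^{q^j}$ as coordinates in a basis over $\F$. Each of these is a polynomial of degree at most $Q^2$ on $\F_{Q^3}$. So $C_K$ lies in the Reed--Solomon code of degree $DQ^2\le\theta Q^3$. Do the same for $K'$. The bivariate test, with $\delta^2=2\rho$, gives a polynomial $f$ that agrees with $u$ and $v$ outside a $4\rho$ fraction.

By the distance of the Reed--Solomon code, $f$ equals $u$ on at least $95\%$ of the lines in the first direction, and equals $v$ on at least $95\%$ of the lines in the second. On the subgrid where these lines cross, $f$ lies in the tensor product of the two punctured local codes. So it agrees there with an element of $C_K\otimes C_{K'}$, and by the degree bounds it equals that element everywhere.

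Finally, $f$ is the only element of $C_K\otimes C_{K'}$ within $4\rho$ of $u$. It is therefore invariant under translation by the stabilizer of $g$, and descends to $X$.
\end{proof}

We now prove Lemma~\ref{lem:correct}. Let $\tilde f$ be the given function. Let $a,b$ range over $\{1,2\}$, and write $\bar a=3-a$ and $\bar b=3-b$. Lemma~\ref{lem:ps}, applied on every orbit, gives $f^0_{ab}\in\calA_{K_a}\cap\calA_{K_b'}$ within $O(\beta)$ of $\tilde f$. Choose $f_{ab}\in\calA_{K_a}\cap\calA_{K_b'}$ to minimize
\[\sum_a\mu(f_{a1}\ne f_{a2})+\sum_b\mu(f_{1b}\ne f_{2b})+\frac1{100}\sum_{a,b}\mu(f_{ab}\ne f^0_{ab}).\]
The minimum is $O(\beta)$, so each $f_{ab}$ is within $O(\beta)$ of $\tilde f$. We show that the four functions are equal.

Let $X_a$ be the union of the $K_a$-orbits on which $f_{a1}$ and $f_{a2}$ are not identical. Let $Y_b$ be the union of the $K_b'$-orbits on which $f_{1b}$ and $f_{2b}$ are not identical. On each such orbit, the two functions differ on at least a $1-\theta$ fraction. Hence $s=\sum_a\mu(X_a)+\sum_b\mu(Y_b)$ is $O(\beta)$.

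Call an orbit $X$ of $K_aK_b'$ \emph{heavy} if $\mu_X(X_a)+\mu_X(Y_b)\ge1/20$, and let $W_{ab}$ be the union of the heavy orbits. On any orbit $X$, we could replace $f_{ab}$ by the function that Lemma~\ref{lem:ps} gives for $u=f_{a\bar b}$ and $v=f_{\bar ab}$. Minimality therefore implies
\[(1-\theta)\big(\mu_X(X_a)+\mu_X(Y_b)\big)\ \le\ 200\,\mu_X(f_{a\bar b}\ne f_{\bar ab})+\tfrac1{100}\ \le\ 200\,\mu_X(X_{\bar a}\cup Y_{\bar b})+\tfrac1{100}.\]
So $\mu_X(X_{\bar a}\cup Y_{\bar b})\ge10^{-4}$ when $X$ is heavy. The set $W_{ab}$ is invariant under both $K_a$ and $K_b'$, so Lemma~\ref{lem:expand}(3) gives
\[10^{-4}\mu(W_{ab})\le s\,\mu(W_{ab})+2\theta\sqrt{s\,\mu(W_{ab})}.\]
As $s$ is small, this yields $\mu(W_{ab})=O(\theta^2s)$.

Every point with $f_{11}\ne f_{21}$ lies in $Y_1$, and also in $Y_2\cup X_1\cup X_2$. Lemma~\ref{lem:expand}(3) gives $\mu(Y_1\cap Y_2)\le s^2+\theta s$. Within an orbit of $K_aK_1'$, membership of $\kappa\kappa'g$ in $Y_1$ depends only on $\kappa$, and membership in $X_a$ depends only on $\kappa'$. These events are independent, so $\mu(Y_1\cap X_a)\le\mu(W_{a1})+\mu(Y_1)/20$. Altogether,
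\[(1-\theta)\mu(Y_1)\le s^2+\theta s+O(\theta^2s)+\mu(Y_1)/10.\]
The same holds for $Y_2$, $X_1$ and $X_2$. Summing gives $s\le O(s+\theta)\cdot s$, so $s=0$.

We have found a function $f$, within $O(\beta)$ of $\tilde f$, that satisfies the constraints of $K_1,K_2,K_1',K_2'$. Repeat the argument with $K_3$ in place of $K_2$. The new function is within $O(\beta)$ of $f$, and both lie in $\calA_{K_1'}\cap\calA_{K_2'}$, so they are equal by Lemma~\ref{lem:product}(2). Thus $f\in\calA_{K_3}$. Symmetrically $f\in\calA_{K_3'}$, and so $f\in\calA$. \qed

\section{Proof of Lemma~\ref{lem:cover}}\label{app:cover}

Write $\alpha_\gamma$ for one of the lifts $\alpha_\gamma^\Lambda$; the choice matters only up to $O(\eta)$. The distance $\partial$ is invariant under composition with a lift on either side.

Every element of $TK_a$ is a product of at most seven elements of the groups $TH_i$, and likewise on the right. The groups $TH_i$ and $T'H_j'$ commute inside a common window. Therefore
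\begin{equation}\label{eq:commute}
\partial(\alpha_\gamma\alpha_{\gamma'},\alpha_{\gamma'}\alpha_\gamma)=O(\eta)\qquad\text{for all }\gamma\in TK_a,\ \gamma'\in T'K_b'.
\end{equation}
A \emph{right lift} is a lift of an element of $G'$. The \emph{defect} of a right lift $\phi$ is the maximum of $\partial(\phi\alpha_\gamma,\alpha_\gamma\phi)$ over $\gamma\in\bigcup_iH_i$. Defect is subadditive under composition and is unchanged by inversion.

\paragraph{Step 1: reducing the defect.} We claim that if a lift $\phi$ of $\gamma'\in G'$ has defect $\beta$, smaller than a suitable absolute constant, then $\phi$ is within $O(\beta+\eta)$ of a lift of $\gamma'$ with defect $O(\sqrt\eta)$.

Consider the pairs $(g,b)$, where $b$ is a bijection from the fiber over $g$ to the fiber over $\gamma'g$. Each $K_a$ acts on these pairs by conjugation through $\alpha^{\Lambda_0K_a}$. It therefore acts orthogonally on real functions of the pairs, with the norm $\|v\|^2=\E_g\sum_bv(g,b)^2$. Define $\Delta_i$ using one of the two groups $K_a$ that contain $H_i$. Put $\Delta=\sum_i\Delta_i$ and $\calE(v)=\langle\Delta v,v\rangle=\sum_i\|\Delta_iv\|^2$.

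Call $v$ \emph{stochastic} if every $v(g,\cdot)$ is a probability vector. For such $v$, using the other group containing $H_i$ changes $\Delta_iv$ by $O(\sqrt\eta)$ in norm. So Lemma~\ref{lem:expand}(1) gives
\[\|\Delta v\|^2\ge(1-2\lambda)\calE(v)-O(\sqrt\eta).\]
The function $v^+=v-\Delta v/3$ is again stochastic. Since $0\le\Delta\le3$, it satisfies
\[\|v^+-v\|\le\sqrt{\calE(v)},\qquad\calE(v^+)\le\calE(v)-\tfrac13\|\Delta v\|^2\le\tfrac34\calE(v)+O(\sqrt\eta).\]
Start from the indicator $v_0$ of $\phi$, which has $\calE(v_0)=O(\beta+\eta)$, and iterate. The energy $\calE$ decreases geometrically until it is $O(\sqrt\eta)$. At that point we have a stochastic $v$ with $\calE(v)=O(\sqrt\eta)$ and $\|v-v_0\|^2=O(\beta+\eta)$.

The function $g\mapsto\max_bv(g,b)$ has mean greater than $0.9$, and by Lemma~\ref{lem:expand}(2) it has variance $O(\sqrt\eta)$. So it exceeds $3/4$ outside a set of measure $O(\sqrt\eta)$. Let $\phi'$ use a most likely $b$ on each fiber. Then $\partial(\phi,\phi')=O(\|v-v_0\|^2)$.

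Let $\gamma\in H_i$. If the maxima at $g$ and $\gamma g$ both exceed $3/4$ but the maximizers do not correspond under $\gamma$, then $v$ and $\gamma v$ differ by at least $1/2$ at $\gamma g$. Since $\|\gamma v-v\|^2\le4\calE(v)$, the defect of $\phi'$ is $O(\sqrt\eta)$. This proves the claim.

\paragraph{Step 2: a group of lifts.} Let $\delta=O(\sqrt\eta)$ bound both the defects produced in Step 1 and the defects of the $\alpha_{\gamma'}$ with $\gamma'\in T'K_b'$. Consider the right lifts with defect at most $\delta$. If two of them lift the same element, the set of fibers on which they agree is invariant up to $2\delta$ under each $\gamma\in\bigcup_iH_i$. By Lemma~\ref{lem:expand}(2), their distance is either $O(\delta)$ or $1-O(\delta)$. So being at distance less than $1/2$ is an equivalence relation on these lifts.

Multiply two classes by composing representatives and applying Step 1, which moves the composition by $O(\delta)$. The dichotomy above makes this product well defined and associative. We obtain a group $\widetilde G$ with a homomorphism to $G'$.

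Its kernel has at most $k!$ elements. Indeed, among $k!+1$ lifts of the identity, two agree on each fiber. So some pair agrees on at least a $(k!+1)^{-2}\ge\ell^{-2}$ fraction of the fibers. Since $\delta=O(\ell^{-3.5})$, this pair is equivalent.

The classes of the $\alpha_{\gamma'}$ give homomorphisms $T'K_b'\to\widetilde G$. Let $E$ be the subgroup generated by their images. It maps onto $G'$, with a kernel $Z$ of order less than $\ell$, and it is generated by elements of order $\ell$. Such an element acts trivially on $Z$ by conjugation, because $\ell$ is a prime larger than $|Z|$. So $Z$ is central in $E$.

The abelianization of $E$ is an $\ell$-group. It is also a quotient of $Z$, because $G'$ is perfect, so it is trivial. Thus $E$ is a perfect central extension of $\SL_3(R)$. By Steinberg's theorem~\cite{St}, the group $\SL_3$ over a finite field with more than four elements has trivial Schur multiplier. Hence $Z=1$.

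Choosing representatives of the elements of $E$, we get a lift $\phi_\gamma$ of every $\gamma\in G'$ such that
\begin{equation}\label{eq:action}
\partial(\alpha_{\gamma'}\phi_\gamma,\ \phi_{\gamma'\gamma})=O(\delta)\qquad\text{for all }\gamma'\in T'K_b',\ \gamma\in G'.
\end{equation}

\paragraph{Step 3: renumbering.} Pick $g_0\in G$ at random. For each $\gamma\in G'$, number the fiber over $\gamma g_0$ by transporting the numbering of the fiber over $g_0$ along $\phi_\gamma$. In this numbering, $\alpha_{\gamma'}$ is trivial on the fiber over $\gamma g_0$ whenever the two lifts in \eqref{eq:action} agree on the fiber over $g_0$.

So we can fix $g_0$ such that, for each $b$, the distance from $\alpha_{\gamma'}$ to the trivial lift is $O(\delta)$ on average over $\gamma'\in T'K_b'$. Every element of $T'K_b'$ is a product of two uniformly distributed elements. The bound therefore holds for every $\gamma'\in T'K_b'$.

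For $\gamma\in TK_a$, write $\alpha_\gamma(g,i)=(\gamma g,\pi_\gamma(g)i)$, where $\pi_\gamma(g)\in S_k$. By \eqref{eq:commute}, we have $\Pr_g[\pi_\gamma(\gamma'g)\ne\pi_\gamma(g)]=O(\delta)$ for all $\gamma'\in\bigcup_jH_j'$. By Lemma~\ref{lem:expand}(2), $\pi_\gamma$ equals a constant $s_\gamma$ outside a set of measure $O(\delta)$. The map $\gamma\mapsto s_\gamma$ is then a homomorphism $TK_a\to S_k$. It is trivial, because $TK_a$ is generated by elements of prime order $\ell>k$.

Finally, every element of a window is the product of an element of some $TK_a$ and an element of some $T'K_b'$, both lying in that window. So every $\alpha_\gamma^\Lambda$ is within $O(\delta)=O(\sqrt\eta)$ of the trivial lift. \qed

\end{document}
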